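\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sd}{sd}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\tg}{\widetilde g}
\newcommand{\eps}{\epsilon}
\newcommand{\fm}{\mathfrak m}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}

\begin{document}

\title[Fractional Green functions and Serrin's problem]{Fractional Green functions and Serrin's problem on rough domains}
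\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Serrin's theorem for the fractional Laplacian $(-\Delta)^s$ on Lipschitz and chord-arc domains: if the torsion function has constant fractional normal derivative almost everywhere, then the domain is a ball. The main ingredient is a characterization of the sets on which the Green function $g$ behaves like $\delta^s$, where $\delta$ is the distance to the boundary. For a bounded open set with Ahlfors regular boundary and interior corkscrews, $\ln(g/\delta^s)$ has boundary values that control it in the sense of $BMO$ if and only if the set has exterior corkscrews. No connectivity is assumed. The logarithm cannot be removed: in contrast with the theorem of David, Jerison and Semmes, for each $p>0$ there is a chord-arc domain on which the boundary value of $g/\delta^s$ is not in $L^p$.
\end{abstract}

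\medskip\noindent{\bf Key words:} Fractional Laplacian, Green function, overdetermined problem, chord-arc domain, regularized distance, corona decomposition.

\tableofcontents

\section{Introduction}

\subsection{Motivation and predecessors}

Let $n\ge2$ and $0<s<1$, and consider the fractional Laplacian
\[
Lu(x)=(-\Delta)^su(x)=c_{n,s}\,\mathrm{p.v.}\int_{\R^n}\frac{u(x)-u(z)}{|x-z|^{n+2s}}\,dz .
\]
Let $\Omega\subset\R^n$ be bounded and open, and put $\delta=\dist(\cdot,\partial\Omega)$. Suppose that $u$ vanishes outside $\Omega$ and that $u$ and $Lu$ are bounded in $\Omega$. If $\Omega$ is smooth, then $u/\delta^s$ is continuous up to the boundary \cite{RS1}. Its boundary value takes the place of the normal derivative, for instance in the Pohozaev identity \cite{RS2}. This paper answers two questions about this quotient on rough domains.

The first concerns overdetermined problems. Serrin \cite{Ser} proved that a $C^2$ domain whose torsion function has constant normal derivative is a ball. Whether this holds for Lipschitz domains, with the condition imposed almost everywhere, was a long-standing question, settled by Figalli and Zhang \cite{FZ}. For the fractional Laplacian, the theorem is due to Dalibard and G\'erard-Varet \cite{DG} for smooth planar domains and $s=\frac12$, and to Fall and Jarohs \cite{FJ} for $C^2$ sets and all $n$ and $s$. To our knowledge the Lipschitz case has remained open. The moving plane argument of \cite{FJ} uses smoothness at the critical position, and the regularity theory of \cite{DSS} starts from flat viscosity solutions. Besides, an almost everywhere condition may say little about the solution inside the domain. For the Green function of the Laplacian, this is illustrated by the pseudospheres of Lewis and Vogel \cite{LV}.

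This leads to the second question. On which rough domains does the Green function have a nonzero fractional normal derivative which determines its size inside the domain? For the Laplacian, the answer is given by the $A_\infty$ property of harmonic measure. It holds on Lipschitz domains \cite{Da} and on chord-arc domains \cite{DJ,Sem}. Among uniform domains with Ahlfors regular boundary, it characterizes the chord-arc ones \cite{HMU,AHMNT}.

For $s<1$, the boundary Harnack principle holds on every open set \cite{Bo,SW,BKK}, but it compares solutions with each other and not with $\delta^s$. The closest work that we know is by Colombo, Fern\'andez-Real and Ros-Oton \cite{CFR}. On bounded Lipschitz domains they prove a fractional version of Dahlberg's theorem and the $L^2$ solvability of the Dirichlet problem, together with a square estimate for the Green function on the level sets of $\delta$. See \cite{MY} for applications. An upper bound of that kind does not by itself produce a boundary limit, or prevent the limit from vanishing. We shall also see that no such bound holds on all chord-arc domains.

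Our method comes from the paper \cite{FLM} of Feneuil, Li and Mayboroda on second order operators. They compare a positive solution $u$ with a smooth distance $D$, of the type introduced in \cite{DFM}, through the function $\ln(u/D)$. Flatness coefficients measure how far $D$ is from being affine. The equation is then tested against the distance divided by $u$, on each regime of a corona decomposition. We keep this scheme, but two of its inputs are not available. A flattening change of variables does not preserve $L$. More seriously, \cite{FLM} controls a boundary term by the $A_\infty$ property, whose analogue for $g/\delta^s$ is false (Proposition \ref{Pcount}).

\subsection{Statements of the main results}

Write $E=\partial\Omega$ and $\sigma=\mathcal H^{n-1}|_E$. The set $E$ is \emph{Ahlfors regular} if $\sigma(B(\xi,r))\approx r^{n-1}$ for $\xi\in E$ and $0<r<\diam\Omega$.

\begin{definition}\label{Dcork}
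The set $\Omega$ has interior corkscrews if there is $c>0$ such that, for $\xi\in E$ and $0<r<\diam\Omega$, the set $\Omega\cap B(\xi,r)$ contains a ball $B(A_r(\xi),cr)$. It has exterior corkscrews if $B(\xi,r)\setminus\overline\Omega$ always contains a ball of radius $cr$. A \textbf{corkscrew set} is a bounded open set with Ahlfors regular boundary that has both interior and exterior corkscrews.
\end{definition}

Bounded Lipschitz domains are corkscrew sets. Bounded chord-arc domains are the corkscrew sets that also satisfy the Harnack chain condition. A corkscrew set may have infinitely many components.

Let $G$ be the Green function of $L$ in $\Omega$, extended by zero. We fix $x_0\in\Omega$ and put $g=G(\cdot,x_0)$. A \emph{nontangential limit} at $\xi\in E$ is a limit as $x\to\xi$ in $\{x\in\Omega:|x-\xi|\le A\delta(x)\}$, for every $A$. Our smooth distance is
\begin{equation}\label{defD}
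D(x)=\Big(c_n\int_{\R^n\setminus\Omega}\frac{dz}{|x-z|^{n+1}}\Big)^{-1},\qquad\text{where}\quad c_n\int_{\R^n}\frac{dz}{(1+|z|^2)^{\frac{n+1}2}}=\pi .
\end{equation}

\begin{theorem}\label{Main1}
Let $\Omega\subset\R^n$ be a bounded open set with Ahlfors regular boundary and interior corkscrews. The following are equivalent.
\begin{enumerate}[(i)]
\item $\Omega$ has exterior corkscrews.
\item The function $g/\delta^s$ has a nontangential limit $k(\xi)\in(0,\infty)$ at $\sigma$-almost every $\xi$, and there are $C,r_0>0$ such that
\begin{equation}\label{MainBMO}
\fint_{B(\xi,r)}\Big|\ln k-\ln\frac{g(A_r(\xi))}{r^s}\Big|\,d\sigma\le C\qquad\text{for }\xi\in E,\ 0<r<r_0 .
\end{equation}
\item The bound \eqref{MainBMO} holds for some measurable $k:E\to(0,\infty)$ and some $C,r_0>0$.
\end{enumerate}
In this case $E$ is uniformly rectifiable, $\ln k\in BMO(\sigma)$, and
\begin{equation}\label{MainCM}
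\int_{\Omega\cap B(\xi,r)}\Big|\frac{\nabla g}{g}-s\frac{\nabla D}{D}\Big|^2\delta\,dx\le Cr^{n-1}\qquad\text{for }\xi\in E,\ 0<r<r_0 .
\end{equation}
Under (i), the numbers $C$ and $r_0/\delta(x_0)$ depend only on $n$, $s$, and the Ahlfors regularity and corkscrew constants.
\end{theorem}

We deduce that the fractional normal derivative exists, and that Hopf's lemma holds, almost everywhere.

\begin{corollary}\label{Cor}
Let $\Omega$ be a corkscrew set, $f\in L^\infty(\Omega)$, and $u=\int G(\cdot,z)f(z)\,dz$. Then $u/\delta^s$ has a finite nontangential limit $\sigma$-almost everywhere. If $f\ge0$ and $f\not\equiv0$, the limit is positive $\sigma$-almost everywhere.
\end{corollary}

The overdetermined problem therefore makes sense on every corkscrew set, and we can solve it there.

\begin{theorem}\label{Main2}
Let $\Omega\subset\R^n$ be a corkscrew set, and let $f:[0,\infty)\to[0,\infty)$ be locally Lipschitz. Let $u\in C(\R^n)$ satisfy
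\[
(-\Delta)^su=f(u)\ \text{ and }\ u>0\ \text{ in }\Omega,\qquad u=0\ \text{ in }\R^n\setminus\Omega .
\]
Suppose that the nontangential limit of $u/\delta^s$ equals a constant $\sigma$-almost everywhere. Then $\Omega$ is a ball, and $u$ is radial and nonincreasing about its center.
\end{theorem}

The equation is understood in distributions. Serrin's problem is the case $f\equiv1$. We point out two limitations. Our proof uses the Caffarelli--Silvestre extension, so it does not cover other stable operators. It also uses the condition $f\ge0$, which is not needed on $C^2$ sets \cite{FJ}.

By the John--Nirenberg inequality, $k^p$ and $k^{-p}$ are integrable for some $p>0$ depending on $\Omega$. For the Laplacian, $k$ is the Poisson kernel, so one can always take $p=1$ in the first statement. Nothing of the sort is true for $s<1$.

\begin{proposition}\label{Pcount}
For all $n\ge2$, $s\in(0,1)$ and $p>0$, there is a bounded chord-arc domain in $\R^n$ for which $k\notin L^p(\sigma)$.
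\end{proposition}

\subsection{Main steps of the proofs}\

\medskip\noindent{\bf Step 1: An approximate solution.} We extend $g$ to a solution $\tg$ of a degenerate local equation in $\R^{n+1}_+$. The Poisson integral of the indicator function of $\R^n\setminus\Omega$ gives a smooth signed distance $d$ which extends $D$. Inserting $d$ in the solution for a half-space gives an approximate solution $V$. We study $w=\ln(\tg/V)$.

\medskip\noindent{\bf Step 2: The linear errors are divergences.} The equation for $w$ has errors that are linear in a flatness coefficient $\alpha$, whereas only $\alpha^2$ satisfies a Carleson condition. We write these errors as divergences of fields of size $\alpha$, up to terms of size $\alpha^2$.

\medskip\noindent{\bf Step 3: A stopping time on $w$.} We integrate the equation for $(w-\text{const})^2$ over a region where $w$ is almost constant. The boundary term then has the same sign as the energy, so it is estimated together with the energy and no $A_\infty$ property is needed. The result is a corona decomposition with $w$ almost constant on each regime, which gives (ii).

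\medskip\noindent{\bf Step 4: Symmetry.} In the situation of Theorem \ref{Main2}, the bound \eqref{MainBMO} turns the almost everywhere condition into the uniform estimate $u\approx\delta^s$. If $L_\eps$ is $L$ with a regularized kernel, it follows that $L_\eps u$ is asymptotically a function of $u$, even in the boundary layer. The first variation under continuous Steiner symmetrization then vanishes, and this forces symmetry.

\subsection{Organisation of the paper}

Section \ref{SMisc} collects known facts. Section \ref{Salpha} treats the coefficients $\alpha$, and Section \ref{Sdist} the functions $d$ and $w$. Sections \ref{Sflat} and \ref{Scorona} carry out Steps 2 and 3, and prove (i)$\implies$(ii), \eqref{MainCM} and Corollary \ref{Cor}. Theorem \ref{Main2} is proved in Section \ref{SSerrin}. The implication (ii)$\implies$(iii) is trivial, and (iii)$\implies$(i) is proved in Section \ref{Sconv}. Section \ref{Scount} contains the example for Proposition \ref{Pcount}.

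\section{Miscellaneous}\label{SMisc}

Unless we say otherwise, implicit constants depend only on $n$, $s$, and the Ahlfors regularity and corkscrew constants. We write $\sd_O$ for the signed distance to the boundary of an open set $O$, positive in $O$.

\subsection{Dyadic cubes and uniform rectifiability}

An Ahlfors regular set $E$ carries a system $\D$ of dyadic cubes \cite{Ch,DS}. For each $j$ with $2^{-j}\le\diam E$, the cubes of side $\ell(Q)=2^{-j}$ form a partition of $E$, and these partitions are nested. Each cube has a center $\xi_Q\in Q$ with
\[
E\cap B(\xi_Q,a_0\ell(Q))\subset Q\subset B(\xi_Q,\ell(Q)),
\]
for a fixed $a_0\in(0,1)$. Cubes of different generations are regarded as distinct. The family $\D(Q_0)$ consists of $Q_0$ and its descendants.

The boundary of a corkscrew set is uniformly rectifiable \cite{DJ,Sem}. Hence, by \cite{DS}, the numbers
\[
\beta(\xi,t)=\inf_{\Pi\text{ hyperplane}}t^{-n}\int_{B(\xi,t)}\dist(\cdot,\Pi)\,d\sigma
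\]
satisfy
\begin{equation}\label{betaCM}
\int_0^r\int_{B(\xi_0,r)}\beta(\xi,t)^2\,d\sigma(\xi)\frac{dt}t\lesssim r^{n-1}\qquad\text{for }\xi_0\in E,\ r>0 .
\end{equation}

\subsection{Preliminary PDE estimates}

A function is \emph{$s$-harmonic} where it solves $Lv=0$. The Green function is symmetric, and $0<G(x,z)\lesssim|x-z|^{2s-n}$ on $\Omega\times\Omega$.

\begin{lemma}[\cite{Bo,BKK}]\label{Lknown}
Let $\Omega$ be a bounded open set.
\begin{enumerate}[(a)]
\item (Poisson formula.) If $B=B(x_1,R)\subset\Omega\setminus\{x_0\}$ and $x\in B$, then
\[
g(x)\gtrsim\int_{\R^n\setminus B}\Big(\frac{R^2-|x-x_1|^2}{|z-x_1|^2-R^2}\Big)^s\frac{g(z)}{|x-z|^n}\,dz .
\]
\item (Harnack inequality.) If $v\ge0$ on $\R^n$ is $s$-harmonic in $B(x,r)\cup B(x',r)$ and $|x-x'|\le Ar$, then $v(x)\le C_Av(x')$.
\item (Boundary Harnack principle.) If $\xi\in E$, $x,x'\in\Omega\cap B(\xi,r)$ and $z,x_0\in\Omega\setminus B(\xi,2r)$, then $G(x,z)/g(x)\approx G(x',z)/g(x')$. For every $z\in\Omega$, the quotient $G(x,z)/g(x)$ has a limit as $x\to\xi$ in $\Omega$.
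\end{enumerate}
\end{lemma}

The two balls in (b) may lie in different components of $\Omega$. The next lemma goes back to \cite[Lemmas 3--5]{Bo} for Lipschitz domains. The upper bound in \eqref{growth} uses only the volume density of the complement, and the other estimates hold for sets with interior corkscrews by \cite{SW}.

\begin{lemma}
Let $\Omega$ be a corkscrew set. There is $\eta>0$ such that, for $\xi\in E$ and $0<r\le R\le\delta(x_0)/4$,
\begin{gather}
\sup_{B(\xi,r)}g+r^{2s}\int_{|z-\xi|>r}\frac{g(z)\,dz}{|z-\xi|^{n+2s}}\lesssim g(A_r(\xi)),\label{carl}\\
\Big(\frac rR\Big)^{2s-\eta}\lesssim\frac{g(A_r(\xi))}{g(A_R(\xi))}\lesssim\Big(\frac rR\Big)^{\eta}.\label{growth}
\end{gather}
\end{lemma}

We also use the interior H\"older and Schauder estimates for $L$ \cite[Section 2]{RS1}, and the following Liouville theorem \cite[Theorem 4.1]{RS3}. A continuous function which is $s$-harmonic in $\{x_n>0\}$, vanishes in $\{x_n\le0\}$, and is $O(|x|^{2s-\eta})$ at infinity, is a multiple of $(x_n)_+^s$.

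The following standard consequence lets us pass from $g$ to other solutions.

\begin{lemma}\label{Ltransfer}
Let $\Omega$, $f$ and $u$ be as in Corollary \ref{Cor}. Then $u/g$ is bounded near $E$ and has a nontangential limit at every $\xi\in E$. If $f\ge0$ and $f\not\equiv0$, then $u/g$ is also bounded away from zero near $E$.
\end{lemma}

\begin{proof}
Here constants may depend on $\Omega$, $x_0$ and $A$. Let $t=|x-\xi|\le A\delta(x)$ be small. For $|z-\xi|\ge4t$, apply Lemma \ref{Lknown}(c) with $r=\min\{|z-\xi|/2,\delta(x_0)/4\}$ and $x'=A_r(\xi)$. With \eqref{growth}, this gives $G(x,z)/g(x)\lesssim|z-\xi|^{\eta-n}$. Also
\[
\int_{B(\xi,4t)}G(x,z)\,dz\lesssim t^{2s}\lesssim t^\eta g(x).
\]
Taking for $\xi$ a nearest boundary point of $x$, we see that $u/g$ is bounded. The limit exists by dominated convergence. If $f\geq0$ and $f\not\equiv0$, then $f$ is bounded below by a positive constant on a compact set $K\subset\Omega$ of positive measure. Harnack's inequality in the second variable gives $G(x,z)\gtrsim g(x)$ for $z\in K$ and $x$ near $E$.
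\end{proof}

\subsection{The extension}

Points of $\R^{n+1}$ are written $X=(x,y)$, and $e$ is the unit vector in the $y$ direction. We identify $\R^n$ with $\{y=0\}$ and put $\delta(X)=\dist(X,E)$. Let $a=1-2s$ and $\cL=\Delta+\frac ay\partial_y$. Define
\begin{equation}\label{defext}
\tg(X)=c\,|y|^{2s}\int_{\R^n}\frac{g(z)}{|X-z|^{n+2s}}\,dz,\qquad\tg(x,0)=g(x),
\end{equation}
where $c$ is chosen so that the kernel has mass one. By \cite{CS}, $\tg$ is a weak solution of $\diver(|y|^a\nabla v)=0$ away from $(\R^n\setminus\Omega)\cup\{x_0\}$. The extension of $(x_n)_+^s$ is $2^{-s}(\sqrt{x_n^2+y^2}+x_n)^s$.

The Harnack inequality holds for this equation, and the Poincar\'e inequality holds for the weight $|y|^a$ \cite{FKS}. If $v$ is a solution in a ball $2B$ centered on $\{y=0\}$, even in $y$, and $r$ is the radius of $B$, then
\begin{equation}\label{interior}
\sup_B\Big(|v|+r|\nabla v|+r^2\frac{|\partial_yv|}{|y|}\Big)\lesssim\Big(r^{-n-1-a}\int_{2B}v^2|y|^a\,dX\Big)^{1/2}.
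\end{equation}
For $v$ and its derivatives in $x$, see \cite{FKS} and \cite[Section 2]{CSS}. The last term is then handled by the identity $y^a\partial_yv=-\int_0^yt^a\Delta_xv\,dt$.

\section{Flatness coefficients of corkscrew sets}\label{Salpha}

From here to the end of Section \ref{SSerrin}, $\Omega$ is a corkscrew set. For $X=(x,y)\notin E$, put
\begin{equation}\label{defalpha}
\alpha(X)=\frac{\delta(X)}{\delta(x_0)}+\inf_H\int_{\Omega\triangle H}\frac{\delta(X)\,dz}{(\delta(X)+|x-z|)^{n+1}},
\end{equation}
where $H$ runs over the open half-spaces of $\R^n$. The first term keeps us away from the pole when $\alpha$ is small. Clearly
\begin{equation}\label{slow}
\alpha(X)\approx\alpha(X')\qquad\text{if }\ |X-X'|\lesssim\delta(X)\approx\delta(X').
\end{equation}
For $Q\in\D$ we set $X_Q=(\xi_Q,\ell(Q))$ and $\alpha_Q=\alpha(X_Q)$.

\begin{lemma}\label{Llimit}
Let $\Omega_j$ be corkscrew sets with uniform constants, with $0\in\partial\Omega_j$ and $\diam\Omega_j\to\infty$. Let $H_j$ be half-spaces such that $|(\Omega_j\triangle H_j)\cap B(0,R)|\to0$ for every $R$. Then $\sd_{\Omega_j}-\sd_{H_j}\to0$ locally uniformly.
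\end{lemma}

\begin{proof}
If a point of $\partial\Omega_j\cap B(0,R)$ is at distance at least $r$ from $\partial H_j$, then one of its two corkscrew balls at scale $r$ lies in $\Omega_j\triangle H_j$. So $\partial\Omega_j\cap B(0,R)$ lies in a slab of width $o(1)$ around $\partial H_j$. The two parts of $B(0,R)$ outside the slab are connected and miss $\partial\Omega_j$. By the hypothesis, for large $j$ the part in $H_j$ lies in $\Omega_j$ and the other lies outside $\Omega_j$. As $R$ is arbitrary, the lemma follows.
\end{proof}

\begin{lemma}\label{Lalpha}
If $\ell(Q_0)\le\delta(x_0)$, then $\sum_{Q\in\D(Q_0)}\alpha_Q^2\,\sigma(Q)\lesssim\sigma(Q_0)$. In particular, $\alpha(\xi,t)\to0$ as $t\to0$ for $\sigma$-almost every $\xi\in E$.
\end{lemma}

\begin{proof}
For $\xi\in E$, let $v(\xi,t)=\min_Ht^{-n}|(\Omega\triangle H)\cap B(\xi,t)|$ if $t<\diam\Omega$, and $v(\xi,t)=1$ otherwise. We first show that
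\begin{equation}\label{vbeta}
v(\xi,t)\lesssim\beta(\xi,4t)\qquad\text{for }t<\diam\Omega .
\end{equation}
We may assume that $\beta(\xi,4t)$ is small. Let $\Pi$ be a minimizing hyperplane and $h=\dist(\cdot,\Pi)$. By Ahlfors regularity, $E\cap B(\xi,3t)$ lies in a thin slab around $\Pi$. By the two corkscrew conditions, one of the two parts of $B(\xi,3t)$ outside the slab lies in $\Omega$ and the other lies outside $\Omega$. Let $H$ be the side of $\Pi$ containing the first part.

Let $z\in(\Omega\triangle H)\cap B(\xi,t)$ with $z\notin\Pi$. The ray from $z$ perpendicular to $\Pi$ and pointing away from $\Pi$ meets $E$ at a point $\zeta\in B(\xi,2t)$, and $|z-\zeta|<h(\zeta)$. So the balls $B(\zeta,h(\zeta))$ cover all such $z$. Choosing a disjoint Vitali subfamily, we get
\[
|(\Omega\triangle H)\cap B(\xi,t)|\lesssim\sum_ih(\zeta_i)^n\lesssim\sum_i\int_{B(\zeta_i,h(\zeta_i)/2)}h\,d\sigma\lesssim t^n\beta(\xi,4t),
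\]
which is \eqref{vbeta}.

Now let $v_j=v(\xi,2^jt)$, with minimizing half-spaces $H_j$ (arbitrary ones if $2^jt\geq\diam\Omega$). For $m\ge j$,
\[
|(H_j\triangle H_{j+1})\cap B(\xi,2^mt)|\lesssim(v_j+v_{j+1})(2^mt)^n .
\]
This is trivial unless $v_j+v_{j+1}$ is small. In that case the corkscrews force both hyperplanes to meet $B(\xi,2^{j-1}t)$. Their inner normals then differ by $O(v_j+v_{j+1})$, and their signed distances to $\xi$ by $O((v_j+v_{j+1})2^jt)$, which gives the bound. Hence $|(\Omega\triangle H_0)\cap B(\xi,2^mt)|\lesssim(2^mt)^n\sum_{j\le m}v_j$, and
\[
\alpha(\xi,t)\lesssim\frac t{\delta(x_0)}+\sum_{j\ge0}2^{-j}v_j\lesssim\frac t{\ell(Q_0)}+\sum_{j:\,2^jt\le\ell(Q_0)}2^{-j}\beta(\xi,2^{j+2}t).
\]
The lemma follows from the Cauchy--Schwarz inequality, \eqref{betaCM} and \eqref{slow}.
\end{proof}

\section{A smooth signed distance and its comparison with the Green function}\label{Sdist}

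\subsection{Construction of $d$}

Put
\[
I_-(X)=c_n\int_{\R^n\setminus\Omega}\frac{dz}{|X-z|^{n+1}},\qquad I_+(X)=c_n\int_{\Omega}\frac{dz}{|X-z|^{n+1}} .
\]
For $y>0$ we have $yI_-+yI_+=\pi$. We define
\begin{equation}\label{defd}
\theta=yI_-,\qquad d=y\cot\theta,\qquad\rho=\frac y{\sin\theta}=\sqrt{d^2+y^2}.
\end{equation}
If $\Omega$ is replaced by a half-space $H$, then $\theta$ is the polar angle of the point $(\sd_H(x),y)$, and so $d=\sd_H(x)$.

\begin{lemma}\label{Ld}
The function $d$ extends to a smooth function on $\R^{n+1}\setminus E$, even in $y$, and $d=D$ on $\Omega$. We have $\rho\gtrsim\delta$ everywhere. Where $\delta\le\delta(x_0)$,
\begin{equation}\label{dbounds}
\rho\approx\delta,\qquad|\nabla^jd|\lesssim\delta^{1-j}\quad(j\le2),\qquad|\partial_yd|\lesssim|y|/\delta ,
\end{equation}
and $\rho+d\approx\delta$ if $x\in\overline\Omega$, while $\rho-d\approx\delta$ if $x\notin\Omega$. There is $\eps_0>0$ such that, if $\alpha(X)<\eps_0$, then any half-space $H$ for which the integral in \eqref{defalpha} is at most $\alpha(X)$ satisfies
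\begin{equation}\label{dflat}
|\nabla^j(d-\sd_H)|\lesssim\alpha(X)\,\delta(X)^{1-j}\quad\text{on }B(X,\delta(X)/2),\qquad j=0,1,2 .
\end{equation}
\end{lemma}

\begin{proof}
By symmetry between $\Omega$ and its exterior, we may assume that $x\in\overline\Omega$. Then $X$ is at distance $\delta(X)$ from $\R^n\setminus\Omega$, so $|\nabla^jI_-|\lesssim\delta^{-1-j}$ at $X$. In particular $\rho\ge y/\theta\gtrsim\delta$. The function $\Xi(y,I)=y\cot(yI)$ is smooth and even in $y$ on $\{I>0,\ |y|I<\pi\}$, with $\Xi(0,I)=1/I$. Since $d=\Xi(y,I_-)$, the first assertion follows.

Suppose that $\delta(X)\le\delta(x_0)$, and rescale so that $\delta(X)=1$. The exterior corkscrews give $I_-\gtrsim1$. The interior ones give $|\Omega\cap B(x,y)|\gtrsim y^n$ for $y>0$, hence $\pi-\theta=yI_+\gtrsim1$. So $(y,I_-)$ lies in a fixed compact subset of the domain of $\Xi$. This proves \eqref{dbounds}, the last bound by evenness. It also gives $\rho+d=\rho(1+\cos\theta)\approx1$.

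If $\eps_0$ is small, Lemma \ref{Llimit} shows that $|\sd_H(x)-\sd_\Omega(x)|\le\frac1{10}$. Then $X$ is at distance at least $\frac9{10}$ from $\R^n\setminus H$, and so from $\Omega\triangle H$. If $I^H_-$ denotes the function $I_-$ associated with $H$, it follows that $|\nabla^j(I_--I^H_-)(X)|\lesssim\alpha(X)$. Since $\sd_H=\Xi(y,I_-^H)$, we obtain \eqref{dflat} at $X$. The same argument applies at the other points of the ball, where the integral in \eqref{defalpha} for this $H$ is $O(\alpha(X))$.
\end{proof}

\subsection{The logarithm of the quotient}

Define
\begin{equation}\label{defw}
V=\Big(\frac{\rho+d}2\Big)^s,\qquad w=\ln\frac{\tg}V .
\end{equation}
Thus $w=\ln(g/D^s)$ on $\Omega$. For smooth boundaries, the half-space solution composed with a signed distance is a familiar barrier in thin free boundary problems; see \cite{DSS}.

\begin{lemma}\label{Lw}
On $\{0<\delta\le\delta(x_0)/4\}$, the function $w$ is $C^1$ up to $y=0$, and
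\begin{equation}\label{wbounds}
|\nabla w|\lesssim1/\delta,\qquad|\partial_yw|\lesssim|y|/\delta^2 .
\end{equation}
For every $\kappa>0$ there is $\eps>0$ such that
\begin{equation}\label{wsmall}
\delta|\nabla w|+|\rho/\delta-1|\le\kappa\qquad\text{wherever }\alpha<\eps .
\end{equation}
\end{lemma}

\begin{proof}
Let $x\in\overline\Omega$. Then $\ln V$ satisfies \eqref{wbounds} by Lemma \ref{Ld}. So does $\ln\tg$: use \eqref{defext} if $|y|\ge\delta/10$, and use \eqref{interior} with the Harnack inequality otherwise. If $x\notin\Omega$, we use $(\rho+d)(\rho-d)=y^2$ to write
\begin{equation}\label{wext}
w=\ln\int_\Omega\frac{g(z)\,dz}{|X-z|^{n+2s}}+s\ln(\rho-d)+\text{const}.
\end{equation}
Here $|X-z|\ge\delta(X)$, and \eqref{wbounds} follows.

If \eqref{wsmall} fails for some $\kappa$, it fails at points $X_j$ with $\alpha(X_j)\to0$, for corkscrew sets $\Omega_j$ with uniform constants. Translate and dilate so that $0\in\partial\Omega_j$ and $|X_j|=\delta(X_j)=1$. The distance from the pole to the boundary then tends to infinity. By Lemma \ref{Llimit}, after rotations we have $\sd_{\Omega_j}\to x_n$ locally uniformly. We may assume that $X_j\to X_\infty$. By \eqref{dflat}, $d_j\to x_n$ in $C^1$ near $X_\infty$, and so $\rho_j(X_j)\to1$.

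Multiply the Green functions $g_j$ by constants so that $g_j(e_n)=1$. By \eqref{carl} and \eqref{growth}, for each $R\ge1$ and all large $j$,
\[
\sup_{B(0,R)}g_j\lesssim R^{2s-\eta},\qquad\int_{|z|>R}\frac{g_j(z)}{|z|^{n+2s}}\,dz\lesssim R^{-\eta}.
\]
The same estimates and interior regularity show that the $g_j$ are locally equicontinuous. A subsequence therefore converges locally uniformly and in $L^1((1+|z|)^{-n-2s}dz)$. By the Liouville theorem the limit is $(x_n)_+^s$.

If $X_\infty\notin\{x_n<0,\,y=0\}$, then $\tg_j$ converges in $C^1$ near $X_\infty$ to the extension of $(x_n)^s_+$, by \eqref{defext} and \eqref{interior}. Otherwise the integral in \eqref{wext} converges in $C^1$ near $X_\infty$. In both cases $\nabla w_j(X_j)$ tends to the gradient of the function $w$ of the half-space, which is zero. This is a contradiction.
\end{proof}

\section{The flat case}\label{Sflat}

\subsection{The equation for $w$}

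We work in the set where $y>0$ and $\alpha<\eps_0$, with $\eps_0$ small. Define the weights
\begin{equation}\label{defMP}
M=\frac{y^aV^2}{\rho},\qquad P=\frac M\rho ,\qquad\text{so that}\quad M\le\Big(\frac y\rho\Big)^{1-2s}.
\end{equation}
We multiply the equation $\diver(y^a\nabla\tg)=0$ by $V^2/(\rho\,\tg)$. This factor is our version of the test function $t/u$ of \cite{FLM}. Since $\tg=Ve^w$, we obtain
\begin{equation}\label{eqw}
\diver(M\nabla w)+P\,\nabla\rho\cdot\nabla w+M|\nabla w|^2=-M\frac{\cL V}V .
\end{equation}
For a half-space, the right side vanishes and $P\nabla\rho$ is divergence free. The next lemma says that both facts are true to second order, after corrections of first order.

\begin{lemma}\label{LFY}
There are smooth vector fields $F$ and $Y$ such that
\begin{gather}
|F-P\nabla\rho|+|Y|\lesssim\alpha P,\qquad|F\cdot e|+|Y\cdot e|\lesssim yP/\rho,\label{FY1}\\
|\diver F|+\Big|M\frac{\cL V}V+\diver Y\Big|\lesssim\frac{\alpha^2P}\rho .\label{FY2}
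\end{gather}
\end{lemma}

\begin{proof}
The quantities $\rho$, $V$, $M$ and $P$ are explicit functions of the pair $(d,y)$. For any such function $f$, we write $f'$ for its derivative in $d$, and $\dot f$ for its derivative in $y$ with $d$ held fixed. We have
\[
V'=sV/\rho,\qquad V''+\ddot V+\tfrac ay\dot V=0,\qquad|P'|\le4P/\rho ,
\]
and $P$ is homogeneous of degree $-1$ in $(d,y)$. Put
\[
q=|\nabla_xd|,\qquad\nu=(\nabla_xd,0)/q,\qquad h=\diver\nu .
\]
By \eqref{dflat},
\begin{equation}\label{qnu}
|q-1|+|\partial_yd|+\rho|\nabla\nu|\lesssim\alpha .
\end{equation}
The symbol $\mathcal O$ denotes any quantity bounded by $C\alpha^2P/\rho$.

\medskip\noindent{\bf Step 1: The mean curvature term.} Let $f(d,y)$ be homogeneous of degree $-1$, with $|f|+\rho|f'|\lesssim P$. Define
\[
T=f\,(d\,\nu+y\,e),\qquad Y_f=h\,T-(T\cdot\nabla)\nu .
\]
Then $|Y_f|\lesssim\alpha P$ and $Y_f\cdot e=yfh$. We claim that
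\begin{equation}\label{divYf}
\diver Y_f=fh+\mathcal O .
\end{equation}
The second derivatives of $\nu$ cancel, and
\[
\diver Y_f=h\diver T-\sum_{j=1}^{n+1}\partial_j\nu\cdot\nabla T_j .
\]
Each vector $\partial_j\nu$ is orthogonal to $\nu$ and to $e$. It is therefore orthogonal to the gradient of every function of $(d,y)$. So the sum equals $fd\sum_j\partial_j\nu\cdot\nabla\nu_j=\mathcal O$. Next, Euler's relation $df'+y\dot f=-f$ and \eqref{qnu} give
\[
\diver T=q(f+df')+dfh+f+y\dot f+yf'\partial_yd=f+O(\alpha P).
\]
This proves \eqref{divYf}.

\medskip\noindent{\bf Step 2: The field $Y$.} By the chain rule and the equation for $V$ in the variables $(d,y)$,
\[
\cL V=(|\nabla d|^2-1)V''+2\dot V'\,\partial_yd+V'\,\cL d .
\]
Multiply by $y^aV'=sM/V$ and use $y^a(V')^2=s^2P$. This gives
\[
\frac Ms\frac{\cL V}V=\tfrac12(|\nabla d|^2-1)P'+\dot P\,\partial_yd+P\Delta d=\diver(P\nabla d)-\tfrac12(|\nabla d|^2+1)P' .
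\]
Now $\diver(P\nu)=qP'+Ph$ and $|\nabla d-\nu|^2=|\nabla d|^2-2q+1$. Hence
\[
\frac Ms\frac{\cL V}V=\diver\big(P(\nabla d-\nu)\big)+Ph-\tfrac12|\nabla d-\nu|^2P' .
\]
The last term is $\mathcal O$. By \eqref{divYf}, \eqref{qnu} and \eqref{dbounds}, the field $Y=-s\big(P(\nabla d-\nu)+Y_P\big)$ has the required properties.

\medskip\noindent{\bf Step 3: The field $F$.} Let $f_1=dP/\rho$ and $f_2=yP/\rho$. Since $P/\rho$ is homogeneous of degree $-2$, we have $f_1'+\dot f_2=0$. Put
\[
F_0=(f_1-f_2\,\partial_yd)\,\nu+qf_2\,e .
\]
As $P\nabla\rho=f_1\nabla d+f_2e$, we have $|F_0-P\nabla\rho|\lesssim\alpha P$. Using $\partial_yq=\nu\cdot\nabla\partial_yd$, we compute
\[
\diver F_0=q(f_1'+\dot f_2)+(f_1-f_2\,\partial_yd)\,h=f_1h+\mathcal O .
\]
Step 1 applies to $f_1$, and we take $F=F_0-Y_{f_1}$.
\end{proof}

\subsection{Integration over a tree}

For $Q\in\D$ and $A\ge4$, define the Whitney regions
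\[
W_Q^A=\{X:\ y\ge0,\ |X-\xi_Q|\le A\ell(Q),\ \delta(X)\ge\ell(Q)/A\},\qquad W_Q=W_Q^4 .
\]
If $y\geq0$ and $\ell(Q)/2<\delta(X)\le\ell(Q)$, and $Q$ contains a point of $E$ nearest to $X$, then $X\in W_Q$. Each $X\in W_Q^A$ can be joined to $X_Q$ inside $W_Q^{2A}$: go up to the height $A\ell(Q)$, move horizontally, and go down.

Write $w_Q=w(X_Q)$. If $8A\ell(Q)\le\delta(x_0)$, then \eqref{wbounds} and \eqref{defMP} give
\begin{equation}\label{WQ}
\sup_{W_Q^A}|w-w_Q|\le C_A,\qquad\int_{W_Q^A}\frac P\rho\,dX\le C_A\,\sigma(Q).
\end{equation}
By \eqref{slow} and \eqref{wsmall}, if $\alpha_Q$ is small enough in terms of $A$ and $\kappa$, then
\begin{equation}\label{WQsmall}
\alpha+\delta|\nabla w|+|w-w_Q|\le\kappa\qquad\text{on }W_Q^A .
\end{equation}

A \emph{tree} with top $R$ is a family $\cS\subset\D(R)$ which contains $R$, and contains the parent of each of its other members. A cube of $\cS$ is \emph{minimal} if none of its children belongs to $\cS$.

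\begin{lemma}\label{Ltree}
There is $C$ such that, for every small $\kappa>0$, the following holds for some $\eps>0$. Let $\cS$ be a tree with top $R$, such that $\alpha_Q<\eps$ and $|w_Q-w_R|\le\frac18$ for all $Q\in\cS$. Then
\begin{multline}\label{tree}
\int_{\bigcup_{Q\in\cS}W_Q}M|\nabla w|^2\,dX+\sum_{Q\in\cS\text{ minimal}}|w_Q-w_R|^2\sigma(Q)\\
\le C\sum_{Q\in\cS}\alpha_Q^2\,\sigma(Q)+C\kappa^2\sigma(R).
\end{multline}
\end{lemma}

\begin{proof}
By truncation and monotone convergence, we may assume that $\cS$ is finite.

\medskip\noindent{\bf Step 1: The cut-off function.} Let
\[
\ell_\cS(x)=\min_{Q\in\cS}\big(\ell(Q)+|x-\xi_Q|\big),
\]
a positive $1$-Lipschitz function. Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Put
\[
\phi_1=\chi\Big(\frac\rho{\tau\ell_\cS(x)}\Big),\qquad\phi_2=1-\chi\Big(\frac{\tau\rho}{\ell(R)}\Big),\qquad\phi=\phi_1\phi_2 .
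\]
Since $\rho\approx\delta$, we can fix $\tau\le\frac1{16}$, independent of $\cS$ and $\kappa$, so small that $\phi=1$ on $W_Q$ for all $Q\in\cS$, and $\phi_2=1$ where $\delta\le4\ell(R)$.

On the support of $\phi$ we have $\tau\ell_\cS(x)\le\rho\le2\ell(R)/\tau$. Given a point of the support, take a cube that realizes $\ell_\cS(x)$, and pass to an ancestor in $\cS$ whose side is comparable to $\rho$. This shows that the support is contained in $\bigcup_{Q\in\cS}W_Q^A$ for a constant $A$. After increasing $A$, the support of $\phi_1\nabla\phi_2$ lies in $W_R^A$, and the segments used in Step 3 lie in $W^A_Q$. We choose $\eps$ so that \eqref{WQsmall} holds for all $Q\in\cS$.

\medskip\noindent{\bf Step 2: The integration by parts.} Put $z=w-w_R$. For small $\kappa$ we have $|z|\le\frac14$ on the support of $\phi$. Consider the field
\[
Z=(z^2+C_1\kappa^2)F+2z\,(M\nabla w-Y),
\]
where $C_1$ is a large constant and $C_1\kappa^2\le1$. By \eqref{eqw} and \eqref{FY2},
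\[
\diver Z=2(1-z)M|\nabla w|^2+2\big(z(F-P\nabla\rho)-Y\big)\cdot\nabla w+O(\alpha^2P/\rho).
\]
By \eqref{FY1}, the relation $M=\rho P$ and Young's inequality,
\begin{equation}\label{divZ}
\diver Z\ge M|\nabla w|^2-C\alpha^2P/\rho .
\end{equation}

Where $\nabla\phi_1\ne0$, it is a positive multiple of $\nabla\rho-(\rho/\ell_\cS)\nabla\ell_\cS$, and $\rho/\ell_\cS\le\frac18$. Also $|\nabla\rho|=1+O(\alpha)$ by \eqref{qnu}. Hence $F\cdot\nabla\phi_1\ge\frac12P|\nabla\phi_1|$. Since $|M\nabla w-Y|\lesssim\kappa P$, we can fix $C_1$ so large that
\begin{equation}\label{Zphi1}
Z\cdot\nabla\phi_1\ge\tfrac14z^2P\,|\nabla\phi_1| .
\end{equation}
On $W_R^A$ we have $|z|\le\kappa$, so $|Z|\lesssim\kappa^2P$ there. Therefore
\begin{equation}\label{Zphi2}
\int\phi_1|Z\cdot\nabla\phi_2|\,dX\lesssim\kappa^2\sigma(R).
\end{equation}

The support of $\phi$ is compact and does not meet $E$. On it, $|Z\cdot e|\lesssim yP/\rho=O(y^{2-2s})$ by \eqref{wbounds} and \eqref{FY1}. So there is no flux through $\{y=0\}$, and $\int_{y>0}\diver(\phi Z)\,dX=0$. With \eqref{divZ}--\eqref{Zphi2} and \eqref{WQ}, this gives
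\begin{equation}\label{tree2}
\int\phi M|\nabla w|^2\,dX+\frac14\int z^2P\,|\nabla\phi_1|\,\phi_2\,dX\lesssim\sum_{Q\in\cS}\alpha_Q^2\,\sigma(Q)+\kappa^2\sigma(R).
\end{equation}

\medskip\noindent{\bf Step 3: The minimal cubes.} Let $Q$ be minimal and $\ell=\ell(Q)$. A cube of $\cS$ either has side at least $\ell$ or is disjoint from $Q$. Hence $\ell_\cS\ge a_0\ell/2$ on $B(\xi_Q,a_0\ell/2)$. It follows that, for a small $c\leq a_0/2$ depending on $\tau$ and for all $x\in B(\xi_Q,c\ell)$,
\[
\phi_1(x,c\ell)=0\qquad\text{and}\qquad\phi_1(x,\ell)=1 .
\]
On the vertical segment between these two points we have $\phi_2=1$, $P\approx1/\ell$, and $z^2\ge\frac12|w_Q-w_R|^2-\kappa^2$. Integrating first in $y$, we get
\[
|w_Q-w_R|^2\sigma(Q)\lesssim\kappa^2\sigma(Q)+\int_{B(\xi_Q,c\ell)\times(0,\infty)}z^2P\,|\nabla\phi_1|\,\phi_2\,dX .
\]
The minimal cubes are disjoint, and so are the balls $B(\xi_Q,c\ell(Q))$. We sum over $Q$ and use \eqref{tree2} to obtain \eqref{tree}.
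\end{proof}

\section{Corona decomposition and proof of (i)$\implies$(ii)}\label{Scorona}

Let $r_0$ be a small multiple of $\delta(x_0)$. The stopping time below is modeled on the one for angles in \cite{DS}. For harmonic measure, a decomposition with almost constant density appears in \cite{GMT}.

\begin{lemma}\label{Lcorona}
Let $0<\lambda\le\frac18$ and $\ell(Q_0)\le4r_0$. Then $\D(Q_0)$ is the disjoint union of a family $\cB$ and of trees $\cS$, with tops $R_\cS$, such that each tree satisfies \eqref{tree},
\[
|w_Q-w_{R_\cS}|\le\lambda\qquad\text{for }Q\in\cS,
\]
and
\begin{equation}\label{packing}
\sum_{Q\in\cB}\sigma(Q)+\sum_\cS\sigma(R_\cS)\le C_\lambda\,\sigma(Q_0).
\end{equation}
\end{lemma}

\begin{proof}
Let $\kappa$ be a small multiple of $\lambda$, and take $\eps$ as in Lemma \ref{Ltree} and its proof. Let $\cB$ be the family of cubes of $\D(Q_0)$ with $\alpha_Q\ge\eps$. By Lemma \ref{Lalpha}, $\sum_{Q\in\cB}\sigma(Q)\lesssim\eps^{-2}\sigma(Q_0)$.

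Take a cube $R$ of largest side which is neither in $\cB$ nor in a tree already built, and start a tree $\cS$ at $R$. Whenever $Q\in\cS$, and every child $Q'$ of $Q$ satisfies $Q'\notin\cB$ and $|w_{Q'}-w_R|\le\lambda$, add all the children of $Q$ to $\cS$. Repeating this construction exhausts $\D(Q_0)\setminus\cB$.

Let $Q$ be a minimal cube of $\cS$ with no child in $\cB$. It has a child $Q'$ with $|w_{Q'}-w_R|>\lambda$. Since $X_{Q'}\in W_Q$, we have $|w_Q-w_R|\ge\lambda-\kappa\ge\lambda/2$. By \eqref{tree}, if $\kappa/\lambda$ is small, these cubes have total measure at most
\[
C\lambda^{-2}\sum_{Q\in\cS}\alpha_Q^2\,\sigma(Q)+\tfrac12\sigma(R).
\]
Let $R^\infty_\cS$ be the set of points of $R$ that lie in no minimal cube. We conclude that
\[
\tfrac12\sigma(R)\le\sigma(R^\infty_\cS)+\sum_{Q\in\cS\text{ with a child in }\cB}\sigma(Q)+C\lambda^{-2}\sum_{Q\in\cS}\alpha_Q^2\,\sigma(Q).
\]
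All small cubes that contain a point of $R_\cS^\infty$ belong to $\cS$, so the sets $R_\cS^\infty$ are disjoint. Summing over the trees and using Lemma \ref{Lalpha}, we obtain \eqref{packing}.
\end{proof}

\begin{proof}[Proof of (i)$\implies$(ii) in Theorem \ref{Main1}]
Fix $Q_0$ as in the lemma. For $\xi\in Q_0$, let $N_\lambda(\xi)$ be the number of tops and of cubes of $\cB$ that contain $\xi$. By \eqref{packing}, $\int_{Q_0}N_\lambda\,d\sigma\le C_\lambda\sigma(Q_0)$. If $N_\lambda(\xi)<\infty$, all small cubes containing $\xi$ belong to one tree, so their values $w_Q$ differ by at most $2\lambda$. Let $\lambda\to0$ along a sequence. We find that $w_Q$ converges to a finite limit $w_\infty(\xi)$ as $Q$ shrinks to $\xi$, for almost every $\xi$.

Take such a point $\xi$ at which also $\alpha(\xi,t)\to0$. Let $x\to\xi$ nontangentially, and choose $Q\ni\xi$ with $\ell(Q)\approx\delta(x)$. By \eqref{WQsmall} and \eqref{wsmall}, $w(x,0)-w_Q\to0$ and $D(x)/\delta(x)\to1$. Hence $g/\delta^s$ has the nontangential limit $k(\xi)=e^{w_\infty(\xi)}$.

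Now take $\lambda=\frac18$. By \eqref{WQ}, the values of $w_Q$ at a cube and at its child differ by at most a constant. So $|\ln k-w_{Q_0}|\lesssim N_{1/8}$ almost everywhere on $Q_0$, and
\[
\fint_{Q_0}|\ln k-w_{Q_0}|\,d\sigma\lesssim1 .
\]
For $r<r_0$, the set $E\cap B(\xi,r)$ meets a bounded number of cubes $Q_0$ with $r\le\ell(Q_0)<2r$. For each of them $|w_{Q_0}-\ln(g(A_r(\xi))/r^s)|\lesssim1$, again by \eqref{WQ}. This proves \eqref{MainBMO}, and hence that $\ln k\in BMO(\sigma)$.
\end{proof}

Corollary \ref{Cor} follows from this and Lemma \ref{Ltransfer}.

\begin{proof}[Proof of \eqref{MainCM}]
Use Lemma \ref{Lcorona} with $\lambda=\frac18$. We apply \eqref{tree} on each tree, and \eqref{wbounds} and \eqref{WQ} on each cube of $\cB$. Summing, we get
\begin{equation}\label{CMext}
\int_{\{y>0,\ |X-\xi|<2r\}}M|\nabla w|^2\,dX\lesssim r^{n-1}\qquad\text{for }\xi\in E,\ r<r_0 .
\end{equation}
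It remains to restrict to $y=0$. Let $x\in\Omega$ with $t=\delta(x)<r_0$, let $X=(x,0)$, and let $B$ be the ball $B(X,t/2)$ of $\R^{n+1}$. We claim that
\begin{equation}\label{trace}
t^2|\nabla w(X)|^2\lesssim\alpha(X)^2+t^{1-n}\int_{B\cap\{y>0\}}M|\nabla w|^2 .
\end{equation}
By \eqref{wbounds}, we may assume that $\alpha(X)$ is small. Let $H$ be as in \eqref{dflat}, and let $V_H$ be the function $V$ of this half-space. It is an even solution in $B$, and
\[
|\ln(V/V_H)|+t|\nabla\ln(V/V_H)|\lesssim\alpha(X)\qquad\text{on }B .
\]
Let $\overline w$ be the mean of $w$ on $B$ for the weight $|y|^a$. The even solution $v=e^{-\overline w}\tg-V_H$ satisfies $|v|\lesssim t^s(|w-\overline w|+\alpha(X))$ on $B$. Moreover $M\approx(y/t)^a$ on $B\cap\{y>0\}$. Now \eqref{interior} for $v$ and the Poincar\'e inequality for $w$ give \eqref{trace}.

Divide \eqref{trace} by $t$ and integrate over $x\in\Omega\cap B(\xi,r)$. Lemma \ref{Lalpha}, Fubini's theorem and \eqref{CMext} give \eqref{MainCM}.
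\end{proof}

\section{Proof of Theorem \ref{Main2}}\label{SSerrin}

In this section constants may depend on $\Omega$, $f$ and $u$.

\subsection{Uniform estimates}

By Lemma \ref{Ltransfer}, \eqref{carl} and \eqref{growth}, the Green potential of $f(u)$ is continuous and vanishes on $E$. By the maximum principle it equals $u$, and so $f(u)\not\equiv0$. Lemma \ref{Ltransfer} then gives $u\approx g$ near $E$. Since $k>0$ almost everywhere, the constant in the boundary condition is positive. Dividing $u$ by it and changing $f$ accordingly, we assume that it is $1$.

Then $k\approx1$ almost everywhere, and \eqref{MainBMO} gives $g(A_r(\xi))\approx r^s$ for \emph{every} $\xi\in E$ and $r<r_0$. By the Harnack inequality,
\begin{equation}\label{usim}
u\approx\delta^s\qquad\text{in }\Omega .
\end{equation}

Fix $\gamma$ with $\max\{1,2s\}<\gamma<\min\{2,1+2s\}$. For $x\in\Omega$ and $r=\delta(x)$, the function $v(z)=r^{-s}u(x+rz)$ satisfies $|v(z)|\lesssim(1+|z|)^s$, and $Lv=r^sf(r^sv)$ in $B(0,1)$. Since $f$ is locally Lipschitz, finitely many applications of the interior estimates bound $v$ in $C^{1,\gamma-1}(B(0,\frac12))$, uniformly in $x$. Hence $u\in C^s(\R^n)\cap C^1(\Omega)$, and
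\begin{equation}\label{ureg}
|\nabla u(x)|\lesssim\delta(x)^{s-1},\qquad|2u(x)-u(x+z)-u(x-z)|\lesssim\delta(x)^{s-\gamma}|z|^\gamma
\end{equation}
for $x\in\Omega$ and $z\in\R^n$. For $|z|\ge\delta(x)/2$, the second bound follows from $u\in C^s$.

\subsection{The boundary layer}

For $0<\eps\le1$, put
\[
K_\eps(z)=\frac{c_{n,s}}{(|z|^2+\eps^2)^{\frac{n+2s}2}},\qquad L_\eps v=\|K_\eps\|_{L^1}\,v-K_\eps*v .
\]
We have $0\le c_{n,s}|z|^{-n-2s}-K_\eps(z)\lesssim|z|^{-n-2s}\min\{1,\eps^2|z|^{-2}\}$. So the bound $u\in C^s$ and \eqref{ureg} give
\begin{equation}\label{Leps}
|L_\eps u|\lesssim\eps^{-s},\qquad|L_\eps u-f(u)|\lesssim\eps^{-s}(\eps/\delta)^{\gamma-s}\qquad\text{in }\Omega .
\end{equation}
The same bounds hold for $(x_n)_+^s$ in the upper half-space, with $f=0$. Thus $L_1[(x_n)_+^s]=\psi(x_n)$ for a continuous function $\psi$ with $|\psi(t)|\lesssim\min\{1,t^{s-\gamma}\}$ for $t>0$. In $\Omega$, define
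\begin{equation}\label{defe}
e_\eps=L_\eps u-f(u)-\eps^{-s}\psi\big(u^{1/s}/\eps\big).
\end{equation}

\begin{lemma}\label{Llayer}
As $\eps\to0$, we have $\int_\Omega\delta^{s-1}|e_\eps|\,dx\to0$.
\end{lemma}

\begin{proof}
By \eqref{usim} and \eqref{Leps}, $|e_\eps|\lesssim\eps^{-s}\min\{1,(\eps/\delta)^{\gamma-s}\}$. For $j\in\mathbb Z$, let $J_j(\eps)$ be the part of the integral over $\{2^{j-1}\eps<\delta\le2^j\eps\}$. This set has measure $O(2^j\eps)$, by Ahlfors regularity. Hence
\[
J_j(\eps)\lesssim\min\{2^{js},2^{j(2s-\gamma)}\},
\]
which is summable in $j$. It is therefore enough to show that $J_j(\eps)\to0$ for each fixed $j$. By Ahlfors regularity and Fubini's theorem,
\[
J_j(\eps)\le C_j\int_E\ \sup_{\Omega\cap B(\xi,2^{j+1}\eps)}\eps^s|e_\eps|\ d\sigma(\xi).
\]
The integrand is bounded. We show that it tends to zero at each $\xi$ where $\alpha(\xi,t)\to0$ and $u/\delta^s$ has nontangential limit $1$. Almost every point has these properties.

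Let $\eps_i\to0$. By Lemma \ref{Llimit}, along a subsequence the signed distances of the sets $\Omega_i=(\Omega-\xi)/\eps_i$ converge locally uniformly to $z\cdot\nu$, for a unit vector $\nu$. The functions $u_i(z)=\eps_i^{-s}u(\xi+\eps_iz)$ vanish at $0$ and have bounded $C^s$ seminorms. By the boundary condition, they converge locally uniformly to $(z\cdot\nu)_+^s$. Hence $L_1u_i(z)\to\psi(z\cdot\nu)$ locally uniformly. For $z\in\Omega_i$,
\[
\eps_i^s\,e_{\eps_i}(\xi+\eps_iz)=L_1u_i(z)-\psi\big(u_i(z)^{1/s}\big)+O(\eps_i^s).
\]
The right side converges locally uniformly to $\psi(z\cdot\nu)-\psi((z\cdot\nu)_+)$. This continuous function vanishes on $\{z\cdot\nu\ge0\}$, which contains all limits of points of $\Omega_i$. The lemma follows.
\end{proof}

\subsection{Symmetry}

The functional $\Lambda$ below is the first variation along Brock's continuous Steiner symmetrization, which was applied to overdetermined problems in \cite{BH}. Its strict sign for interaction energies is due to Carrillo, Hittmeir, Volzone and Yao \cite{CHVY}. Delgadino and Vaughan \cite{DV} treated fractional seminorms by regularizing the kernel. We give the short computation that we need.

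Write $x=(t,x')\in\R\times\R^{n-1}$. Consider the triples $(x',\lambda,I)$, where $\lambda>0$ and $I=(a_I,b_I)$ is a connected component of $\{t:u(t,x')>\lambda\}$. Let $c_I$ be the midpoint of $I$. Let $\fm$ be the measure on triples given by
\[
\int\Phi\,d\fm=\int_{\R^{n-1}}\int_0^\infty\sum_I\Phi(x',\lambda,I)\,d\lambda\,dx' .
\]
At both endpoints of $I$ we have $u=\lambda$. So the one-dimensional area formula and \eqref{ureg} give, for Borel functions $\varphi$ on $\Omega$,
\begin{equation}\label{area}
\int\big(|\varphi(a_I,x')|+|\varphi(b_I,x')|\big)\,d\fm\le2\int_\Omega|\varphi|\,|\partial_1u|\,dx\lesssim\int_\Omega\delta^{s-1}|\varphi|\,dx .
\end{equation}
In particular $\fm$ is finite. For bounded $\varphi$, define
\[
\Lambda(\varphi)=\int c_I\,\big(\varphi(b_I,x')-\varphi(a_I,x')\big)\,d\fm .
\]
This functional vanishes on every function of $u$. By \eqref{defe}, $K_\eps*u+e_\eps$ is a function of $u$. Since the $c_I$ are bounded, \eqref{area} and Lemma \ref{Llayer} give
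\begin{equation}\label{Lambda0}
\Lambda(K_\eps*u)=-\Lambda(e_\eps)\longrightarrow0\qquad\text{as }\eps\to0 .
\end{equation}

For two triples $(x',\lambda,I)$ and $(z',\mu,J)$, put
\[
\Theta_\eps=\int_I\int_J\partial_1K_\eps(t-\tau,x'-z')\,d\tau\,dt .
\]
This quantity is bounded for fixed $\eps$, and it changes sign when the triples are exchanged. Writing $u$ as the integral of the indicator functions of its superlevel sets, we find
\begin{equation}\label{Lambda1}
\Lambda(K_\eps*u)=\iint c_I\,\Theta_\eps\,d\fm\,d\fm=\frac12\iint(c_I-c_J)\,\Theta_\eps\,d\fm\,d\fm .
\end{equation}
Let $m=c_I-c_J$, and let $S$ be the convolution of the indicator functions of $I-c_I$ and $J-c_J$. It is continuous, even, compactly supported, and nonincreasing on $[0,\infty)$. We have
\[
\Theta_\eps=\int_0^\infty\partial_1K_\eps(r,x'-z')\,\big(S(r-m)-S(r+m)\big)\,dr .
\]
If $m>0$, the last factor is nonnegative and not identically zero. Also $\partial_1K_\eps\le\partial_1K_1<0$ for $r>0$. Together with antisymmetry, this shows that
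\[
m\,\Theta_\eps\le m\,\Theta_1\le0,\qquad\text{and}\qquad m\,\Theta_1<0\ \text{ if }m\ne0 .
\]
By \eqref{Lambda0} and \eqref{Lambda1}, $\iint m\,\Theta_1\,d\fm\,d\fm=0$. So $c_I$ equals a constant $c^*$ for $\fm$-almost every triple.

Hence, for almost every $(x',\lambda)$, the set $\{t:u(t,x')>\lambda\}$ is empty or is one interval centered at $c^*$. By continuity, $u$ is symmetric about $\{x_1=c^*\}$ and nonincreasing in $|x_1-c^*|$. This hyperplane contains the barycenter of $u$. The argument applies in every direction, so $u$ is radial and nonincreasing about its barycenter. Therefore $\Omega=\{u>0\}$ is a ball. \qed

\section{The converse}\label{Sconv}

We prove (iii)$\implies$(i) in Theorem \ref{Main1}. The set $\Omega$ now has an Ahlfors regular boundary and interior corkscrews, and constants may also depend on the constant in \eqref{MainBMO}. It is enough to find, for each small cube $Q_0$, a ball outside $\overline\Omega$ whose radius is comparable to $\ell(Q_0)$ and which lies in $B(\xi_{Q_0},2\ell(Q_0))$.

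Let $b=\ln k$, and let $b_Q$ be its mean on $Q$. By \eqref{MainBMO}, $b\in BMO$. The John--Nirenberg inequality and the orthogonality of martingale differences give
\begin{equation}\label{mart}
\sum_{Q\in\D(Q_0)}\ \sum_{Q'\text{ child of }Q}|b_{Q'}-b_Q|^2\sigma(Q')\lesssim\sigma(Q_0).
\end{equation}
Let $m$ be a large integer. We claim that there is $Q\in\D(Q_0)$, with $\ell(Q)\ge c(m)\ell(Q_0)$, such that $|b_{Q'}-b_Q|\le1$ for all descendants $Q'$ in the next $m$ generations. Indeed, a cube $Q$ without this property contributes at least $c'(m)\sigma(Q)$ to \eqref{mart} within those generations. If the property failed for all cubes $0,m,\dots,Jm$ generations below $Q_0$, the sum would be at least $Jc'(m)\sigma(Q_0)$. This bounds $J$ and proves the claim.

Put $\ell=\ell(Q)$ and $\Theta=e^{b_Q}$. Let $x\in\Omega\cap B(\xi_Q,a_0\ell/2)$ with $\delta(x)\ge2^{-m}\ell$. A point of $E$ nearest to $x$ lies in one of the cubes $Q'$ above, with $\ell(Q')\approx\delta(x)$. By \eqref{MainBMO} and the Harnack inequality,
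\begin{equation}\label{gTheta}
g(x)\approx\Theta\,\delta(x)^s\qquad\text{for all such }x,
\end{equation}
with constants that do not depend on $m$.

Let $x_1=A_{a_0\ell/10}(\xi_Q)$ and $R=\delta(x_1)\approx\ell$. The ball $B=B(x_1,R)$ lies in $\Omega$ and touches $E$ at a point $\xi$. Put $\nu=(x_1-\xi)/R$ and $t_j=4^{-j}R$ for $1\le j\le N$. The balls $B(\xi-2t_j\nu,t_j)$ are pairwise disjoint, do not meet $B$, and lie in $B(\xi_Q,a_0\ell/2)$. By Ahlfors regularity, each of them contains a ball $B_j$ of radius $c_1t_j$ such that $2B_j\cap E=\emptyset$. We choose $m=m(N)$ so that $2^{-m}\ell\le c_1t_N$.

Suppose that all the $B_j$ lie in $\Omega$. Then $g\gtrsim\Theta t_j^s$ on $B_j$, by \eqref{gTheta}. At the point $x=\xi+t_N\nu$, Lemma \ref{Lknown}(a) gives
\[
g(x)\gtrsim\sum_{j=1}^N\Big(\frac{t_N}{t_j}\Big)^s\frac{\Theta\,t_j^s}{t_j^n}\,|B_j|\gtrsim N\,\Theta\,t_N^s .
\]
But $\delta(x)=t_N$, so $g(x)\lesssim\Theta t_N^s$ by \eqref{gTheta}. This is impossible if $N$ is a large enough constant. Hence some $B_j$ lies outside $\overline\Omega$, and it is the required ball. \qed

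\section{The chord-arc condition does not give $k\in L^p$}\label{Scount}

We prove Proposition \ref{Pcount}. Since $s<1$, we can fix $\gamma$ with $\max\{0,2s-1\}<\gamma<s$. The classical formula for the fractional Laplacian of a power gives, for $x_n\neq0$,
\begin{equation}\label{power}
L|x_n|^\gamma=4^s\,\frac{\Gamma(\frac{1+\gamma}2)\,\Gamma(\frac{2s-\gamma}2)}{\Gamma(-\frac\gamma2)\,\Gamma(\frac{1+\gamma-2s}2)}\,|x_n|^{\gamma-2s}=-c_0|x_n|^{\gamma-2s},
\end{equation}
with $c_0>0$. We shall remove balls that are too small to destroy this strict subsolution.

\subsection{Construction of $\Omega$}

Fix an integer $N\ge2$ with $(2N)^{p(s-\gamma)}\ge2^{n-1}$. Divide $[0,1]^{n-1}$ into $N^{n-1}$ equal cubes, keep the closed concentric cube of half the side in each, and iterate. Generation $j$ consists of $N^{j(n-1)}$ cubes $Q$ of side $h_Q=(2N)^{-j}$, whose centers $c_Q$ are $2h_Q$-separated. Let $K\subset\{x_n=0\}$ be the limiting Cantor set. For a small $\eps<\frac1{16}$, put
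\[
z_Q=(c_Q,h_Q),\qquad B_Q=B(z_Q,\eps h_Q),\qquad\Omega=B(0,10n)\setminus\Big(K\cup\bigcup_Q\overline{B_Q}\Big),
\]
and take $x_0=-7ne_n$.

The set $\Omega$ is a chord-arc domain, with constants depending on $N$ and $\eps$. Indeed, the balls $B(z_Q,h_Q/4)$ are pairwise disjoint. The spheres attached to the descendants of $Q$, $i$ generations below it, have total area $C2^{-i(n-1)}h_Q^{n-1}$, and $\mathcal H^{n-1}(K)=0$. This gives the upper Ahlfors bound. Each ball $B(\xi,r)$ centered on $\partial\Omega$ contains a piece of size comparable to $r$ of one of the boundary spheres. This gives the lower Ahlfors bound and both corkscrew conditions. Harnack chains are obtained by moving away from $\{x_n=0\}$, going around each $B_Q$ inside $B(z_Q,h_Q/4)$, and crossing $\{x_n=0\}$ through a gap of $K$ when necessary.

\subsection{A subsolution}

Let $\zeta\in C_c^\infty(B(0,\frac14))$ satisfy $0\le\zeta\le1$ and $\zeta=1$ on $B(0,\frac18)$. Put
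\[
v(x)=\Big(\frac{\eps^2}{\eps^2+|x|^2}\Big)^{\frac{n-2s}2},\qquad\psi=\zeta v .
\]
It is classical that $Lv>0$. The $C^2$ norm of $(1-\zeta)v$ and the integral of $\psi$ are both $O(\eps^{n-2s})$. Using the first fact for $|x|\le1$ and the second for $|x|>1$, we get
\begin{equation}\label{Lpsi}
L\psi(x)\ge-C\eps^{n-2s}(1+|x|)^{-n-2s}.
\end{equation}
Moreover $\psi\ge5^{-n/2}$ on $B(0,2\eps)$. So the function
\[
\varphi(x)=|x_n|^\gamma-2\cdot5^{n/2}\sum_Qh_Q^\gamma\,\psi\Big(\frac{x-z_Q}{h_Q}\Big)
\]
is negative on each ball $2B_Q$. It is continuous, smooth off $\{x_n=0\}$, and $O(|x_n|^\gamma)$. Summing first within each generation, we have
\[
\sum_Qh_Q^{\gamma-2s}\Big(1+\frac{|x-z_Q|}{h_Q}\Big)^{-n-2s}\lesssim\sum_{h=(2N)^{-j}}h^{\gamma-2s}\Big(1+\frac{|x_n|}h\Big)^{-1-2s}\lesssim|x_n|^{\gamma-2s},
\]
with constants independent of $\eps$. By \eqref{power} and \eqref{Lpsi}, we can fix $\eps$ so small that $L\varphi\le-\frac{c_0}2|x_n|^{\gamma-2s}$ for $x_n\ne0$.

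Let $\varphi_0$ equal $\varphi$ on $\overline{B(0,6n)}$ and $0$ elsewhere. In $B(0,5n)$, the difference $L\varphi_0-L\varphi$ is bounded. So, for a small $h_*>0$,
\[
L\varphi_0<0\qquad\text{in }U=\{x\in\Omega:\ |x|<5n,\ 0<|x_n|<h_*\}.
\]
The set $\{\varphi_0>0\}\setminus U$ lies in a compact subset of $\Omega$. Hence $\varphi_0\le C_2g$ outside $U$ for some $C_2$. The function $\varphi_0-C_2g$ is upper semicontinuous. If it took a positive value, it would attain its maximum at a point of $U$, where $0\le L(\varphi_0-C_2g)=L\varphi_0<0$. We conclude that $\varphi_0\le C_2g$ everywhere.

\subsection{The function $k^p$ is not integrable}

We have just shown that $g(z_Q+\frac14h_Qe_n)\gtrsim h_Q^\gamma$, with a constant independent of $Q$. By the Harnack inequality and \eqref{MainBMO}, for all small $Q$,
\[
\fint_{\partial B_Q}\ln k\,d\sigma\ge\ln\big(h_Q^{\gamma-s}\big)-C .
\]
By Jensen's inequality, $\int_{\partial B_Q}k^p\,d\sigma\gtrsim h_Q^{\,n-1-p(s-\gamma)}$. Summing over the generations $j\ge j_0$, we obtain
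\[
\int_{\partial\Omega}k^p\,d\sigma\gtrsim\sum_{j\ge j_0}2^{-j(n-1)}(2N)^{jp(s-\gamma)}=\infty
\]
by our choice of $N$. This proves Proposition \ref{Pcount}. \qed

\begin{thebibliography}{AHMNT}

\bibitem[AHMNT]{AHMNT} J. Azzam, S. Hofmann, J. M. Martell, K. Nystr\"om, T. Toro. {\em A new characterization of chord-arc domains.} J. Eur. Math. Soc. {\bf 19} (2017), 967--981.

\bibitem[Bo]{Bo} K. Bogdan. {\em The boundary Harnack principle for the fractional Laplacian.} Studia Math. {\bf 123} (1997), 43--80.

\bibitem[BKK]{BKK} K. Bogdan, T. Kulczycki, M. Kwa\'snicki. {\em Estimates and structure of $\alpha$-harmonic functions.} Probab. Theory Related Fields {\bf 140} (2008), 345--381.

\bibitem[BH]{BH} F. Brock, A. Henrot. {\em A symmetry result for an overdetermined elliptic problem using continuous rearrangement and domain derivative.} Rend. Circ. Mat. Palermo {\bf 51} (2002), 375--390.

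\bibitem[CSS]{CSS} L. Caffarelli, S. Salsa, L. Silvestre. {\em Regularity estimates for the solution and the free boundary of the obstacle problem for the fractional Laplacian.} Invent. Math. {\bf 171} (2008), 425--461.

\bibitem[CS]{CS} L. Caffarelli, L. Silvestre. {\em An extension problem related to the fractional Laplacian.} Comm. Partial Differential Equations {\bf 32} (2007), 1245--1260.

\bibitem[CHVY]{CHVY} J. A. Carrillo, S. Hittmeir, B. Volzone, Y. Yao. {\em Nonlinear aggregation-diffusion equations: radial symmetry and long time asymptotics.} Invent. Math. {\bf 218} (2019), 889--977.

\bibitem[Ch]{Ch} M. Christ. {\em A $T(b)$ theorem with remarks on analytic capacity and the Cauchy integral.} Colloq. Math. {\bf 60/61} (1990), 601--628.

\bibitem[CFR]{CFR} R. Colombo, X. Fern\'andez-Real, X. Ros-Oton. {\em The fractional Laplacian in Lipschitz domains: Dahlberg's Theorem and $L^2$-solvability.} Preprint, arXiv:2607.14909.

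\bibitem[Da]{Da} B. Dahlberg. {\em Estimates of harmonic measure.} Arch. Rational Mech. Anal. {\bf 65} (1977), 275--288.

\bibitem[DG]{DG} A.-L. Dalibard, D. G\'erard-Varet. {\em On shape optimization problems involving the fractional Laplacian.} ESAIM Control Optim. Calc. Var. {\bf 19} (2013), 976--1013.

\bibitem[DFM]{DFM} G. David, J. Feneuil, S. Mayboroda. {\em Dahlberg's theorem in higher co-dimension.} J. Funct. Anal. {\bf 276} (2019), 2731--2820.

\bibitem[DJ]{DJ} G. David, D. Jerison. {\em Lipschitz approximation to hypersurfaces, harmonic measure, and singular integrals.} Indiana Univ. Math. J. {\bf 39} (1990), 831--845.

\bibitem[DS]{DS} G. David, S. Semmes. {\em Singular integrals and rectifiable sets in $\R^n$: Beyond Lipschitz graphs.} Ast\'erisque {\bf 193} (1991).

\bibitem[DV]{DV} M. G. Delgadino, M. Vaughan. {\em Continuous symmetrizations and uniqueness of solutions to nonlocal equations.} arXiv preprint.

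\bibitem[DSS]{DSS} D. De Silva, O. Savin, Y. Sire. {\em A one-phase problem for the fractional Laplacian: regularity of flat free boundaries.} Bull. Inst. Math. Acad. Sin. (N.S.) {\bf 9} (2014), 111--145.

\bibitem[FKS]{FKS} E. Fabes, C. Kenig, R. Serapioni. {\em The local regularity of solutions of degenerate elliptic equations.} Comm. Partial Differential Equations {\bf 7} (1982), 77--116.

\bibitem[FJ]{FJ} M. M. Fall, S. Jarohs. {\em Overdetermined problems with fractional Laplacian.} ESAIM Control Optim. Calc. Var. {\bf 21} (2015), 924--938.

\bibitem[FLM]{FLM} J. Feneuil, L. Li, S. Mayboroda. {\em Green functions and smooth distances.} arXiv:2211.05318.

\bibitem[FZ]{FZ} A. Figalli, Y. R.-Y. Zhang. {\em Serrin's overdetermined problem in rough domains.} J. Eur. Math. Soc. (2025).

\bibitem[GMT]{GMT} J. Garnett, M. Mourgoglou, X. Tolsa. {\em Uniform rectifiability from Carleson measure estimates and $\epsilon$-approximability of bounded harmonic functions.} Duke Math. J. {\bf 167} (2018), 1473--1524.

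\bibitem[HMU]{HMU} S. Hofmann, J. M. Martell, I. Uriarte-Tuero. {\em Uniform rectifiability and harmonic measure, II: Poisson kernels in $L^p$ imply uniform rectifiability.} Duke Math. J. {\bf 163} (2014), 1601--1654.

\bibitem[LV]{LV} J. L. Lewis, A. Vogel. {\em On pseudospheres.} Rev. Mat. Iberoamericana {\bf 7} (1991), 25--54.

\bibitem[MY]{MY} W. Ma, S. Yang. {\em Optimal global Sobolev estimates for fractional Dirichlet problems in bounded Lipschitz domains.} Preprint, arXiv:2610.05753.

\bibitem[RS1]{RS1} X. Ros-Oton, J. Serra. {\em The Dirichlet problem for the fractional Laplacian: regularity up to the boundary.} J. Math. Pures Appl. {\bf 101} (2014), 275--302.

\bibitem[RS2]{RS2} X. Ros-Oton, J. Serra. {\em The Pohozaev identity for the fractional Laplacian.} Arch. Ration. Mech. Anal. {\bf 213} (2014), 587--628.

\bibitem[RS3]{RS3} X. Ros-Oton, J. Serra. {\em Regularity theory for general stable operators.} J. Differential Equations {\bf 260} (2016), 8675--8715.

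\bibitem[Sem]{Sem} S. Semmes. {\em Analysis vs.\ geometry on a class of rectifiable hypersurfaces in $\R^n$.} Indiana Univ. Math. J. {\bf 39} (1990), 1005--1035.

\bibitem[Ser]{Ser} J. Serrin. {\em A symmetry problem in potential theory.} Arch. Rational Mech. Anal. {\bf 43} (1971), 304--318.

\bibitem[SW]{SW} R. Song, J.-M. Wu. {\em Boundary Harnack principle for symmetric stable processes.} J. Funct. Anal. {\bf 168} (1999), 403--427.

\end{thebibliography}
\end{document}
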